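\documentclass[12pt,leqno,oneside]{amsart}

\usepackage{amsmath,amsthm,amssymb,amsfonts}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}

\renewcommand{\a}{\alpha}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\f}{\varphi}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\C}{{\bf C}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\DeclareMathOperator{\SU}{SU}

\title[Diophantine property in rings]
{Diophantine property in finitely generated rings of complex numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Diophantine property, measures of algebraic independence, Mahler's problem, roots of polynomials}
\subjclass[2020]{11J83, 11J82, 30C15, 22E25}

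\begin{document}

\begin{abstract}
We study how small a polynomial with integer coefficients can be at a typical
point of $\C^n$, uniformly in its degree $d$ and its height $H$.
We prove that for almost every $x$ there is a number $C$ such that
$|P(x)|\ge(2H)^{-Cd^n}$ for all non-zero $P$.
The exponent has the order given by the pigeonhole principle.
The result holds for any product of measures of positive dimension, and for $n=1$
the exceptional set has Hausdorff dimension 0.
As a consequence, Varj\'u's theorem on Diophantine pairs of affine transformations
extends to the unit circle.
\end{abstract}

\maketitle

\section{Introduction}
\label{section:introduction}

For positive integers $d$ and $H$, let $\cP(d,H)$ be the set of polynomials in
$\Z[z_1,\ldots,z_n]$ whose degree in each variable is at most $d$ and whose
coefficients are at most $H$ in absolute value.
It has $(2H+1)^{(d+1)^n}$ elements.
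The values of these polynomials at a point $x\in\C^n$ exhaust the ring generated
by the coordinates of $x$, and we ask how close they come to 0.
We call $x$ Diophantine if there is a number $\beta$ such that
\be\label{equation:diophantine}
|P(x)|\ge|\cP(d,H)|^{-\beta}
\ee
for all $d$, all $H$ and all non-zero $P\in\cP(d,H)$.

One can not ask for more.
Suppose for instance that $|x_i|\le1$ for all $i$, and put $N=(d+1)^n$.
The pigeonhole principle gives a non-zero $P\in\cP(d,H)$ with
$|P(x)|\le CNH(H+1)^{-N/2}$, where $C$ is an absolute constant.

When $d$ is fixed and $H$ grows, the behavior at almost every point is well understood.
The optimal exponent was conjectured by Mahler for $n=1$ and
established by Sprind\v zuk \cite{Spr}.
The case of real points in several variables is covered by the work of Kleinbock and
Margulis \cite{KM}.

Less is known when $d$ grows as well.
For $n=1$, almost every point satisfies a bound of the form
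$|P(x)|\ge(2dH)^{-Cd}$, see \cite[Chapter 8]{Bug}.
For general $n$, Chudnovsky conjectured that almost every point satisfies
\be\label{equation:chudnovsky}
\log|P(x)|\ge-C(d+\log H)^{n+1}.
\ee
Following work of Nesterenko \cite{Nes}, this was proved by Amoroso \cite{Amo} in $\C^n$
and by Mikhailov \cite{Mik} in $\R^n$.
For polynomials with bounded coefficients, the exponents in these results exceed the one in
\eqref{equation:diophantine} by a factor $\log d$ and $d$, respectively.

Polynomials with large degree and small coefficients arise naturally in groups.
Let $\g_1,\g_2$ be elements of a Lie group, and let $W_l$ be the set of products of at most
$l$ of the elements $\g_1^{\pm1},\g_2^{\pm1}$.
In the terminology of Gamburd, Jakobson and Sarnak \cite{GJS}, the pair is Diophantine if
for some $\beta$ and all $l$, each element of $W_l$ other than the identity has
distance at least $|W_l|^{-\beta}$ from it.
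They asked whether almost every pair in $\SU(2)$ has this property.
By Bourgain and Gamburd \cite{BG}, this would imply that almost every pair has a spectral gap,
see \cite{PS} for the present state of that conjecture.
Kaloshin and Rodnianski \cite{KR} obtained the lower bound $C^{-l^2}$ for the distance.
Nilpotent groups were treated by Aka, Breuillard, Rosenzweig and de Saxc\'e
\cite{ABRS1,ABRS2}, who also raised the question for the group of motions of the plane.

Varj\'u \cite{Var} considered the pairs of affine transformations
\be\label{equation:generators}
\g_1=\mat x001,\qquad \g_2=\mat 1101.
\ee
He proved that they are Diophantine for all $x$ with $|x|\neq0,1$ outside a set of
Hausdorff dimension 0.
His proof uses that a polynomial with small coefficients has few roots away from the unit circle.
It leaves open the case $|x|=1$, in which the pair consists of a rotation and a translation
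of the plane.

In this paper we prove \eqref{equation:diophantine} for almost every point, in any number
of variables.
We obtain a slightly stronger statement, in which the height is replaced by the average size of the
coefficients.
We write $\|P\|_1$ for the sum of the absolute values of the coefficients of $P$.

\begin{thm}\label{theorem:main}
Let $\mu_1,\ldots,\mu_n$ be Borel probability measures on $\C$.
Suppose that there are numbers $A,\a>0$ such that $\mu_i(D)\le Ar^\a$ for all $i$ and
every disk $D$ of radius $r$.
Then for $\mu_1\times\cdots\times\mu_n$-almost every $x$, there is a number $C$ such that
\be\label{equation:main}
|P(x)|\ge\left(2+\frac{\|P\|_1}{d^n}\right)^{-Cd^n}
\ee
for all $d\ge1$ and all non-zero $P\in\Z[z_1,\ldots,z_n]$ of degree at most $d$ in each variable.
In particular, almost every $x$ is Diophantine.

If $n=1$, then the set of points $x\in\C$ for which there is no such $C$ has Hausdorff dimension $0$.
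\end{thm}

The theorem applies to Lebesgue measure on $\C^n$, on $\R^n$ and on the torus
$|x_1|=\cdots=|x_n|=1$.
It contains \eqref{equation:chudnovsky}, and the proof uses no elimination theory.
The case $n=1$ has the following consequence.

\begin{thm}\label{theorem:group}
The pair \eqref{equation:generators} is Diophantine for all $x\in\C\setminus\{0\}$ outside a set of
Hausdorff dimension $0$.
In particular, this holds for all $x$ on the unit circle outside a set of Hausdorff dimension $0$.
\end{thm}

It also follows that for the same $x$, the $2^l$ possible positions after $l$ steps of the random walk
generated by $z\mapsto xz\pm1$ are $C^{-l}$-separated.
The fine scale behavior of this walk for $|x|=1$ is studied by Drogin and Hern\'andez \cite{DH}.

We do not answer the question of Gamburd, Jakobson and Sarnak for $\SU(2)$, and we do not
treat motions of the plane with two independent angles of rotation.
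Our method needs a family of polynomials that grows slowly when its elements are added to each other.
The polynomials that come from words in those groups do not form such a family.

\section{Outline}
\label{section:outline}

We first recall the obvious argument for $n=1$.
A typical point has distance at least $|\cP(d,H)|^{-C}$ from the roots of all non-zero
elements of $\cP(d,H)$.
Since a polynomial may have $d$ roots, this gives $|P(x)|\ge|\cP(d,H)|^{-Cd}$.
The factor $d$ is lost only if $P$ has many roots near $x$, so we have to control clusters of roots.

Varj\'u does this by counting the polynomials that have a cluster.
On the unit circle, a polynomial with bounded coefficients can have a cluster of size a power of $d$,
and we count the locations of the clusters instead.
Suppose that there are many points $\xi$, at each of which some polynomial in our family has
$K$ roots within distance $2^{-T}$.
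At most of the intermediate scales, this polynomial looks like $c(z-\xi)^k$ with $k\ge K$.
The first $2J$ Taylor coefficients of a sum of $J$ such functions determine the points $\xi$.
We use this on many scales at once, and obtain far more than $2^{KT}$ different sums, each having
at most $K^3$ terms.
On the other hand, such sums have small coefficients, so there are not many of them.

The recovery of points from weighted power sums is Prony's method, and the use of many scales
follows the classical proof of Vinogradov's mean value theorem, see \cite[Chapter 5]{Vau}.
The idea of combining polynomials that are small in the same region goes back to
Sprind\v zuk \cite{Spr}, and it is also central in \cite{Var}.

We fix some notation.
All logarithms are to base 2.
For $X\subset\C$, we denote by $\cH^\a(X)$ the infimum of $\sum r_i^\a$ over all coverings of $X$ by
disks of radii $r_i$.
This is countably subadditive, and a set with $\cH^\a(X)=0$ has Hausdorff dimension at most $\a$.
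We fix $0<\a<1$ and $R\ge1$.
The letter $C$ stands for numbers that depend only on $n$, $\a$ and $R$, and ``large'' means
large in terms of these.

For a non-zero $f\in\C[z]$ and $x\in\C$, we write $f(z)=\sum_jf_j(x)(z-x)^j$ and put
\[
\f_{f,x}(t)=\min_j\,(jt-\log|f_j(x)|),\qquad t\ge0.
\]
Thus $2^{-\f_{f,x}(t)}$ is the largest term of the Taylor expansion at distance $2^{-t}$ from $x$.
In particular,
\be\label{equation:sup}
|f(z)|\le2^{1-\f_{f,x}(t)}\qquad\text{if }|z-x|\le2^{-t-1}.
\ee
The function $\f_{f,x}$ is concave, non-decreasing and piecewise linear.
Its right derivative $k_{f,x}(t)$ is the smallest $j$ that attains the minimum.
One may think of $k_{f,x}(t)$ as the number of roots within distance $2^{-t}$ of $x$.
If $k_{f,x}(t)=0$, then $\f_{f,x}(t)=-\log|f(x)|$.

We say that a set $\cF\subset\C[z]$ is $E$-admissible if the following conditions hold.
\begin{itemize}
\item Every $f\in\cF$ has degree at most $E$, and $|f_j(x)|\le2^E$ for all $j$ and all $|x|\le R$.
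\item For every $M\ge1$, there are at most $(2M)^E$ different sums of $M$ elements of $\cF$.
\end{itemize}
The main step of the proof is the following proposition.

\begin{prp}\label{proposition}
There is a number $C_*\ge1$ depending only on $\a$ and $R$ such that the following holds for all large $E$.
Let $\cF$ be $E$-admissible.
Denote by $X(\cF,E)$ the set of points $|x|\le R$ for which there is a non-zero $f\in\cF$ with
\[
\f_{f,x}(E^{0.64})\le E\qquad\text{and}\qquad|f(x)|<2^{-C_*E}.
\]
Then $\cH^\a(X(\cF,E))\le2^{-E^{1/2}}$.
\end{prp}

To apply this, we need to know that our polynomials are not too small at the scale $2^{-E^{0.64}}$.
For positive integers $d$ and $u$, let $\cP_{d,u}$ be the set of polynomials $P\in\Z[z_1,\ldots,z_n]$
of degree at most $d$ in each variable such that $\|P\|_1\le2^ud^n$.
We write $E_0=ud^n$, and
\[
\Omega=\{x\in\C^n:R^{-1}\le|x_i|\le R\text{ for all }i\}.
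\]
For a multi-index $\g$, we denote by $P_\g(x)$ the coefficient of $(z-x)^\g$ in the Taylor expansion of $P$.

\begin{lem}\label{lemma:derivative}
For every $x\in\Omega$ and every non-zero $P\in\cP_{d,u}$, there is a multi-index $\g$ with
\[
|\g|\le C(E_0\log2E_0)^{1/(n+1)}\qquad\text{and}\qquad|P_\g(x)|\ge2^{-Cd}.
\]
\end{lem}

This is enough for $n\ge2$.
In one variable we need a further estimate.

\begin{lem}\label{lemma:roots}
Let $n=1$ and let $E_0$ be large.
Denote by $X_{d,u}$ the set of points $|x|\le R$ such that some non-zero $P\in\cP_{d,u}$ has
more than $E_0^{1/3}$ roots, counted with multiplicity, within distance $2^{-E_0^{2/5}}$ of $x$.
Then $\cH^\a(X_{d,u})\le2^{-E_0^{1/3}}$.
\end{lem}

These three statements are proved in Section \ref{section:details}.
We now deduce the theorems from them.

\begin{proof}[Proof of Theorem \ref{theorem:main}]
We may assume that $\a<1$.
Almost every $x$ has algebraically independent coordinates, and for $n=1$ there are only countably
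many exceptions.
Each such $x$ lies in $\Omega$ for some integer $R$.
A polynomial $P$ as in the theorem belongs to $\cP_{d,u}$ with $u=\lceil\log(2+\|P\|_1/d^n)\rceil$.
Therefore \eqref{equation:main} holds at $x$ with a suitable constant, if we have
\be\label{equation:goal}
|P(x)|\ge2^{-CE_0}\qquad\text{for all non-zero }P\in\cP_{d,u}
\ee
for all but finitely many pairs $(d,u)$.
There are at most $E_0$ pairs with a given value of $E_0$.
By the Borel--Cantelli lemma, it is enough to show the following for large $E_0$.
The set of $x\in\Omega$ where \eqref{equation:goal} fails has measure $O(2^{-E_0^{1/4}})$, and if $n=1$,
the same bound holds for its content $\cH^\a$.
The claim on the dimension then follows, because $\a$ is arbitrary.

The number of vectors in $\Z^N$ of $l^1$ norm at most $B$ is at most
\[
2^N\binom{N+B}{N}\le\bigl(6(1+B/N)\bigr)^N.
\]
Taking $N=(d+1)^n$ and $B=M2^ud^n$, we see that there are at most $(2M)^{CE_0}$ sums of $M$ elements
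of $\cP_{d,u}$.
The same is true for the image of $\cP_{d,u}$ under any linear map.
Moreover, we have $|P_\g(z)|\le2^ud^n(2R)^{nd}\le2^{CE_0}$ if all $|z_i|\le R$.

First let $n=1$.
Then $\cP_{d,u}$ is $E$-admissible for $E=C_1E_0$ if the constant $C_1$ is large enough.
Let $x\in\Omega\setminus X_{d,u}$, let $P\in\cP_{d,u}$ be non-zero and put $T=E_0^{2/5}$.
Lemma \ref{lemma:derivative} gives
\[
\f_{P,x}(T)\le C(E_0\log2E_0)^{1/2}T+Cd\le CE_0.
\]
Write $P(z)=a\prod_i(z-\beta_i)$.
The Mahler measure of the polynomial $w\mapsto P(x+2^{-t}w)$ is
\[
M_t=|a|\prod_i\max(2^{-t},|x-\beta_i|),
\]
and its largest coefficient has modulus $2^{-\f_{P,x}(t)}$.
The standard inequalities between these quantities give $|\f_{P,x}(t)+\log M_t|\le d$.
Since $x\notin X_{d,u}$, we have $M_t\ge2^{-tE_0^{1/3}}M_T$ for $t\ge T$.
Hence
\[
\f_{P,x}(E^{0.64})\le CE_0+E_0^{1/3}E^{0.64}+2d\le E
\]
if $C_1$ and $E_0$ are large.
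Thus \eqref{equation:goal} holds outside $X_{d,u}\cup X(\cP_{d,u},E)$, and this set is small
by Lemma \ref{lemma:roots} and Proposition \ref{proposition}.

Now let $n\ge2$.
We start from the derivative given by Lemma \ref{lemma:derivative} and remove the differentiations
one variable at a time.
Put $E_1=C_1E_0$ with a large constant $C_1$, and put $E_{i+1}=2C_*E_i$.
For a multi-index $\g$, write
\[
\g^{(i)}=(0,\ldots,0,\g_{i+1},\ldots,\g_n),
\]
so that $\g^{(0)}=\g$ and $\g^{(n)}=0$.
For $x\in\Omega$ and $1\le i\le n$, let $\cF(x,\g,i)$ be the set of the polynomials
\be\label{equation:slice}
f(z)=P_{\g^{(i)}}(x_1,\ldots,x_{i-1},z,x_{i+1},\ldots,x_n),\qquad P\in\cP_{d,u}.
\ee
This set is $E_i$-admissible, and it does not depend on $x_i$.
By Proposition \ref{proposition} and Fubini's theorem, the Borel set of points $x\in\Omega$ with
$x_i\in X(\cF(x,\g,i),E_i)$ has measure at most $A2^{-E_0^{1/2}}$.
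We discard these sets for all $i$ and all $\g\in\{0,\ldots,d\}^n$.
Their total measure is $O(2^{-E_0^{1/4}})$.

Let $x$ be one of the remaining points, and let $P\in\cP_{d,u}$ be non-zero.
By Lemma \ref{lemma:derivative}, there is $\g$ with $|\g|\le E_0^{0.35}$ and $|P_\g(x)|\ge2^{-E_1/2}$.
Suppose that $|P_{\g^{(i-1)}}(x)|\ge2^{-E_i/2}$ for some $1\le i\le n$.
The polynomial \eqref{equation:slice} satisfies $f_{\g_i}(x_i)=P_{\g^{(i-1)}}(x)$, hence
\[
\f_{f,x_i}(E_i^{0.64})\le\g_iE_i^{0.64}+E_i/2\le E_i.
\]
It follows that
\[
|P_{\g^{(i)}}(x)|=|f(x_i)|\ge2^{-C_*E_i}=2^{-E_{i+1}/2}.
\]
After $n$ steps we arrive at \eqref{equation:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:group}]
Let $x$ be a transcendental number that satisfies \eqref{equation:main}.
By induction on the number of factors, as in \cite[Lemma 2]{Var}, each $g\in W_l$ can be written as
\[
g=\mat{x^m}{x^{-l}P(x)}01,\qquad|m|\le l,\quad\deg P\le2l,\quad\|P\|_1\le l.
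\]
If $g\neq1$, then one of the polynomials $P(z)$ and $z^{l+m}-z^l$ is non-zero.
Applying \eqref{equation:main} with $d=2l$, we get $\|g-1\|\ge B^{-l}$ for some $B$ depending only on $x$.
On the other hand, $|W_l|$ grows exponentially, because the products
$\g_2^{e_1}\g_1\cdots\g_2^{e_m}\g_1$ with $e_j\in\{0,1\}$ are distinct.
\end{proof}

\section{Bounding the size of the exceptional sets}
\label{section:details}

\subsection{}
\label{section:derivative}
We begin with Lemma \ref{lemma:derivative}.
It is a version in several variables of the known estimates for polynomials with small coefficients
on arcs of the unit circle, compare with Borwein and Erd\'elyi \cite{BE}.

\begin{proof}[Proof of Lemma \ref{lemma:derivative}]
Put $L=2^ud^n$, $\kappa=\log2L$ and $D_0=(d^n\kappa)^{1/(n+1)}$.
We have $d^n\kappa\le CE_0\log2E_0$, so it is enough to find $\g$ with $|\g|\le CD_0$.
If $\kappa\ge d$, then $D_0\ge d$, and we take for $\g$ the exponent of a monomial of $P$ of maximal
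total degree.
Then $P_\g(x)$ is a non-zero integer.

Suppose that $\kappa<d$ and put $\delta=(\kappa/d)^{1/(n+1)}<1$.
Then $D_0=\delta d=\kappa\delta^{-n}$.
Let $m$ be the maximum of $|x^\beta|$ over the exponents $\beta$ that occur in $P$.
It is attained at a vertex $\beta$ of the Newton polytope, and we denote the corresponding
coefficient by $a_\beta$.
The mean of $\log|P|$ over the torus $|z_i|=2^{s_i}$ is a convex function of $s\in\R^n$.
It equals $\log|a_\beta|+\langle\beta,s\rangle$ on the non-empty open set where this monomial is larger
than the sum of the moduli of the others.
Hence it is at least $\log|a_\beta|+\langle\beta,s\rangle$ everywhere.

It follows that the function $\log(Lm/|P|)$, which is non-negative on the torus $|z_i|=|x_i|$,
has mean at most $\kappa$ there.
The points $y$ of this torus with $|\arg(y_i/x_i)|\le\pi\delta$ for all $i$ form a set of measure $\delta^n$.
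So one of them satisfies
\[
|P(y)|\ge Lm2^{-D_0}.
\]
On the polydisk $|z_i-x_i|\le8\delta|x_i|$, we have $|P|\le Lm(1+8\delta)^{nd}\le Lm2^{12nD_0}$.
Since $|y_i-x_i|\le4\delta|x_i|$, Cauchy's estimate gives
\[
|P_\g(x)(y-x)^\g|\le Lm2^{12nD_0-|\g|}.
\]
If $D=CD_0$ with $C$ large enough, then the terms with $|\g|>D$ contribute at most $|P(y)|/2$
to the Taylor series of $P(y)$.
Thus there is $\g$ with $|\g|\le D$ such that
\[
|P_\g(x)|(4R)^D\ge Lm2^{-D_0-1}(D+1)^{-n}.
\]
This proves the lemma, because $m\ge R^{-nd}$ and $D\le Cd$.
\end{proof}

\subsection{}
\label{section:roots}
The proof of Lemma \ref{lemma:roots} uses a variant of Mahler's inequality for the discriminant \cite{Mah}.
Let $S\in\Z[z]$ be a polynomial without repeated roots, of degree $m$ and Mahler measure $M(S)$.
If $N\ge2$ of its roots lie in a disk of radius $\rho$, then
\be\label{equation:discriminant}
N(N-1)\log\frac1{2\rho m}\le m\log m+2m\log M(S).
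\ee

To see this, list these roots first, as $\beta_1,\ldots,\beta_N$, in order of increasing modulus.
In the Vandermonde matrix of all the roots, replace the row $(\beta_i^p)_{0\le p<m}$ for $i\le N$ by
the divided differences of the functions $z^p$ at $\beta_1,\ldots,\beta_i$.
This divides the determinant by $\prod_{i<j\le N}(\beta_j-\beta_i)$.
Each new entry in row $i$ is a sum of at most $m^{i-1}$ monomials in $\beta_1,\ldots,\beta_i$
of degree at most $m-1$.
By Hadamard's inequality, the discriminant of $S$ is at most
\[
(2\rho m)^{N(N-1)}m^mM(S)^{2m-2}
\]
in absolute value.
As it is a non-zero integer, we obtain \eqref{equation:discriminant}.

\begin{proof}[Proof of Lemma \ref{lemma:roots}]
Put $K=E_0^{1/3}$, $T=E_0^{2/5}$, $\e=\a/100$ and $\ell=1+\lfloor\log d\rfloor$.
We show that a square of side $2^{-\e T}$ does not contain $2d\ell$ points of $X_{d,u}$ whose
mutual distances exceed $2^{1-T}$.
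Then $X_{d,u}$ can be covered by $Cd\ell2^{2\e T}$ disks of radius $2^{1-T}$, which implies the lemma.

Suppose that there are such points, and choose for each of them a polynomial as in the definition
of $X_{d,u}$.
For each point there is an integer $0\le v<\ell$ such that its polynomial has at least
$K/(2^{v+1}\ell)$ distinct roots of multiplicity in $[2^v,2^{v+1})$ within distance $2^{-T}$.
We keep $2d$ points with the same $v$, and put $w=2d/2^v\ge2$.
Let $S$ be the product of the distinct primitive irreducible polynomials of positive degree that
divide one of the $2d$ chosen polynomials with multiplicity at least $2^v$.

The Mahler measure is multiplicative, it is at least 1 on non-zero integer polynomials, and
$M(P)\le\|P\|_1$.
Therefore
\[
m=\deg S\le wd\le2d^2,\qquad\log M(S)\le w\log(2^ud).
\]
The disks of radius $2^{-T}$ around our points are disjoint.
Hence $S$ has $N\ge\max(2,wK/2\ell)$ roots in a disk of radius $\rho=2^{1-\e T}$.
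For large $E_0$ we have $\log(1/2\rho m)\ge\e T/2$, and \eqref{equation:discriminant} gives
\[
\frac{w^2K^2\e T}{16\ell^2}\le Cw^2E_0\log E_0.
\]
This is false for large $E_0$, because $K^2T=E_0^{16/15}$.
\end{proof}

\subsection{}
\label{section:selection}
We turn to Proposition \ref{proposition}.
We fix a number $\e\le\a/100$ that is the reciprocal of an integer.
The next lemma says that the points where a large cluster persists through a long range of scales are rare.

\begin{lem}\label{lemma:clusters}
There is a number $K_0$ depending only on $\e$ such that the following holds.
Let $E\ge2$ and let $\cF$ be $E$-admissible.
Let $K\ge K_0$ be an integer, and let $T$ be a number with
\[
K^{7/4}\le T\qquad\text{and}\qquad K^{8/7}T\ge E.
\]
Denote by $Z(K,T)$ the set of points $|x|\le R$ for which there is a non-zero $f\in\cF$ with
\be\label{equation:cluster}
\f_{f,x}(T)\le E^2,\qquad k_{f,x}(T)\ge K,\qquad k_{f,x}(\e T)\le\e^{-2}K.
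\ee
Then the part of $Z(K,T)$ in any unit square of the standard grid can be covered by
$2^{20\e T}$ squares of side $2^{-T/2}$.
\end{lem}

We prove the lemma by contradiction in this section and the next one.
Here we select the polynomials that we are going to add.
Put
\[
K'=\e^{-2}K,\quad J=\lceil K^{3/5}\rceil,\quad
b=\left\lfloor\frac{\e^4T}{200KJ}\right\rfloor,\quad
N=\left\lfloor\frac Tb\right\rfloor,\quad
\Delta=\frac{20Jb}{\e}.
\]
Throughout, $K_0$ is assumed to be sufficiently large in terms of $\e$.
Since $T\ge K^{7/4}$, we then have
\be\label{equation:parameters}
K^{1/10}\le b\le\e T/2,\qquad Nb\ge T/2,\qquad N\ge100\e^{-4}KJ,\qquad NJ\le K^3.
\ee
By a square of level $\nu$ we mean a half-open dyadic square of side $2^{-\nu b}$.

Suppose that the conclusion fails.
Then the part of $Z(K,T)$ in some unit square meets more than $2^{20\e T}$ squares of level $N$.
We choose a point $\xi$ of $Z(K,T)$ in each of them, together with a polynomial $f^\xi\in\cF$ that
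satisfies \eqref{equation:cluster} at $\xi$.
We thin out this set of points in three steps.

First we make the functions $\f_{f^\xi,\xi}$ almost equal.
Consider the integers
\[
a_j=\left\lfloor\min\bigl(-\log|f^\xi_j(\xi)|,\,E^2\bigr)\right\rfloor,\qquad0\le j\le K'.
\]
They can take at most $(3E^2)^{K'+1}$ sequences of values.
This number is at most $2^{\e T}$, because $E\le T^2$ and $K'\le\e^{-2}T^{4/7}$.
We keep at least $2^{19\e T}$ points that have the same sequence, and we put
\[
\psi(t)=\min_{0\le j\le K'}(jt+a_j).
\]
The function $\psi$ is piecewise linear with at most $K'$ break points.
By \eqref{equation:cluster}, each remaining point satisfies
\be\label{equation:psi}
\psi(t)\le\f_{f^\xi,\xi}(t)<\psi(t)+1\qquad\text{for }\e T\le t\le T.
\ee

Next we separate the points.
The squares of a given level are indexed by $\Z^2$.
For each $\nu=1,\ldots,N$, we keep only the points whose square of level $\nu$ belongs to the most popular
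residue class modulo $16K'+1$.
By \eqref{equation:parameters}, this costs a factor of at most $(16K'+1)^{2N}\le2^{\e T}$.

Finally we make the branching uniform, in the manner of Bourgain \cite{Bou}.
We treat the levels $\nu=N-1,\ldots,0$ in this order.
We classify the occupied squares of level $\nu$ according to the integer part of the logarithm of the
number of their occupied subsquares of level $\nu+1$.
This integer is between $0$ and $2b$.
We keep the class that contains the most points, and denote its integer by $\beta_\nu$.
In each square of this class we keep exactly $2^{\beta_\nu}$ of the occupied subsquares.
All occupied squares of level $\nu+1$ contain the same number of points at this stage.
Hence each level costs a factor of at most $4b+2$, and the total cost is at most $2^{\e T}$.

We denote the set of the remaining points by $Y$.
It has the following properties.
\begin{itemize}
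\item Two distinct squares of level $\nu$ that meet $Y$ have distance at least $16K'2^{-\nu b}$.
\item Each square of level $\nu<N$ that meets $Y$ contains exactly $2^{\beta_\nu}$ squares of level $\nu+1$
that meet $Y$.
\item We have $\beta_0+\cdots+\beta_{N-1}\ge17\e T$.
\end{itemize}

We call a level $\nu<N$ rich if $\nu b\ge\e T$ and $\beta_\nu\ge\e b$.
The levels with $\nu b<\e T$ contribute at most $3\e T$ to $\sum\beta_\nu$, and those with
$\beta_\nu<\e b$ contribute at most $\e T$.
Since $\beta_\nu\le2b$, the number $p$ of rich levels is at least $6\e N$.
We list them as $\nu_1<\cdots<\nu_p$.
We say that an index $i\le p-J$ is good if
\be\label{equation:good}
\nu_{i+1}-\nu_i\le1/\e,\qquad\nu_{i+J}-\nu_i\le J/\e,
\ee
and moreover the interval $[\nu_ib-2\Delta,\nu_ib+2\Delta]$ is contained in $[\e T,T]$
and $\psi$ is linear on it.

We have $\sum_i(\nu_{i+1}-\nu_i)\le N$ and $\sum_i(\nu_{i+J}-\nu_i)\le JN$.
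Thus each inequality in \eqref{equation:good} fails for at most $\e N$ indices.
The condition on the interval fails for at most
\[
(K'+2)(4\Delta/b+1)\le100\e^{-3}KJ\le\e N
\]
indices.
Since $J\le\e N$, there are at least $2\e N$ good indices.
Taking every third of them, we obtain a set $I$ of at least $\e N/2$ good indices such that the
levels $\nu_i$, $i\in I$, differ from each other by at least 3.

We fix a point $x_0\in Y$.
Let $i\in I$.
Inside the square of level $\nu_i$ that contains $x_0$, we choose a square $Q_i$ of level $\nu_i+1$
that meets $Y$ and does not contain $x_0$.
Since $2^{\e b}\ge J$, the square $Q_i$ contains $J$ distinct squares $Q_{i,1},\ldots,Q_{i,J}$
of level $\nu_{i+1}+1$ that meet $Y$.
Each $Q_{i,h}$ contains at least $2^{(J-1)\e b}$ squares of level $\nu_{i+J}+1$ that meet $Y$.
We choose a point of $Y$ in each of these squares, and denote the set of these points by $Y_{i,h}$.

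\subsection{}
\label{section:sums}
We now show that the selected points can be recovered from the sum of their polynomials.

\begin{lem}\label{lemma:sums}
The sums
\[
\sum_{i\in I}\sum_{h=1}^Jf^{\xi_{i,h}},\qquad\xi_{i,h}\in Y_{i,h},
\]
are distinct for distinct choices of the points $\xi_{i,h}$.
\end{lem}

\begin{proof}
Suppose that two different choices $(\xi_{i,h})$ and $(\xi'_{i,h})$ give the same sum.
Let $i$ be the smallest index at which they differ.
We write $\nu=\nu_i$, $\xi_h=\xi_{i,h}$ and $\xi_h'=\xi'_{i,h}$, and we may assume that $\xi_1\neq\xi_1'$.
The terms with indices smaller than $i$ cancel.
We call the terms with indices larger than $i$ the later terms.

Let $r=2^{-t}$ be the distance from $x_0$ to $Q_i$.
Then
\be\label{equation:r}
16K'2^{-(\nu+1)b}\le r\le\sqrt2\cdot2^{-\nu b}.
\ee
Hence $r\le|\xi-x_0|\le(1+1/K')r$ for all $\xi\in Q_i$.
Since $i$ is good, $\psi$ is linear on the interval $[t-\Delta,t+\Delta]$, which lies in $[\e T,T]$.
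Its slope there is an integer $k\le K'$.
The slopes of the functions $\f_{f^\xi,\xi}$ on this interval are at least $K$, so $k\ge K$
by \eqref{equation:psi}.
Let $U$ be the closed disk of radius $2^{-b}r$ around $x_0$.

First we estimate the terms with index $i$.
Let $\xi\in Y\cap Q_i$ and $f=f^\xi$.
We have $|f_j(\xi)|\le2^{js-\psi(s)}$ for all $j$ and all $s\in[\e T,T]$.
Taking $s=t-\Delta$ for $j>k$ and $s=t+\Delta$ for $j<k$, we get
\[
|f_j(\xi)|r^j\le2^{-\psi(t)-|j-k|\Delta}\qquad(j\neq k).
\]
The largest of the numbers $|f_j(\xi)|r^j$ exceeds $2^{-\psi(t)-1}$ by \eqref{equation:psi}.
Therefore
\be\label{equation:leading}
|f_k(\xi)|r^k\ge2^{-\psi(t)-1}.
\ee
For $z\in U$, the ratio $\sigma=|z-\xi|/r$ lies between $1/2$ and $1+2/K'$, so $\sigma^k<8$.
It follows that
\be\label{equation:error}
|f(z)-f_k(\xi)(z-\xi)^k|\le2^{-\psi(t)}\cdot8\cdot2\sum_{j\ge1}2^{-j(\Delta-1)}\le2^{6-\psi(t)-\Delta}.
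\ee

Next let $f^\xi$ be a later term.
Then $\xi$ and $x_0$ lie in the same square of level $\nu+3$, so $\xi\in U$ by \eqref{equation:r}.
Hence $|z-\xi|\le2^{-(t+b-1)}$ for $z\in U$.
By \eqref{equation:sup} and \eqref{equation:psi}, we have
\be\label{equation:later}
|f^\xi(z)|\le2^{1-\psi(t+b-2)}=2^{1-\psi(t)-k(b-2)}\le2^{1-\psi(t)-\Delta}.
\ee
In the last step we used that $K\ge40J/\e$.

Now we construct a linear functional that detects $\xi_1$.
For $\xi\in Q_i$ put $\lambda(\xi)=r/(x_0-\xi)$.
Then $|\lambda(\xi)|\le1$ and $|\lambda(\xi)-\lambda(\xi')|\ge|\xi-\xi'|/2r$.
By \eqref{equation:good}, \eqref{equation:r} and the separation of the squares that meet $Y$, we have
\[
|\lambda(\xi_1)-\lambda(\xi_1')|\ge2^{-2Jb/\e},
\]
and the distance of $\lambda(\xi_1)$ from $\lambda(\xi_h)$ and from $\lambda(\xi_h')$ is at least
$2^{-2b/\e}$ for $h\ge2$.
Consider the polynomial
\[
q(w)=\sum_{j<2J}c_jw^j=(w-\lambda(\xi_1'))\prod_{h=2}^J(w-\lambda(\xi_h))(w-\lambda(\xi_h')).
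\]
It satisfies
\be\label{equation:q}
|q(\lambda(\xi_1))|\ge2^{-6Jb/\e}\qquad\text{and}\qquad\sum_j|c_j|\le2^{2J}.
\ee
Since $k\ge2J$, we can define
\[
\Lambda(g)=\sum_{j<2J}c_j\binom kj^{-1}r^jg_j(x_0),\qquad g\in\C[z].
\]
A direct calculation gives
\[
\Lambda\bigl((z-\xi)^k\bigr)=(x_0-\xi)^kq(\lambda(\xi)),
\]
and Cauchy's estimate on $U$ gives
\[
|\Lambda(g)|\le2^{2J}2^{2Jb}\max_U|g|\le2^{3Jb}\max_U|g|.
\]

We apply $\Lambda$ to the difference of the two sums, which is zero.
It annihilates $(z-\xi)^k$ for each of the points $\xi_h,\xi_h'$ except $\xi_1$.
By \eqref{equation:leading} and \eqref{equation:q}, the term $f^{\xi_1}_k(\xi_1)(z-\xi_1)^k$
contributes at least $2^{-\psi(t)-1-6Jb/\e}$ in absolute value.
What remains is a sum of at most $2NJ$ polynomials, each of which is bounded on $U$ by
\eqref{equation:error} or \eqref{equation:later}.
Thus
\[
2^{-1-6Jb/\e}\le2NJ\cdot2^{3Jb+6-\Delta}.
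\]
This is false, because $\Delta=20Jb/\e$ and $NJ\le K^3\le2^b$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:clusters}]
Lemma \ref{lemma:sums} gives at least $2^{|I|J(J-1)\e b}$ different sums of $|I|J$ elements of $\cF$.
Here $|I|J\le NJ\le K^3$, and
\[
|I|J(J-1)\e b\ge\e^2J^2Nb/4\ge\e^2K^{6/5}T/8.
\]
Since $\cF$ is $E$-admissible, we obtain
\[
\e^2K^{6/5}T/8\le E\log(2K^3)\le K^{8/7}T\log(2K^3).
\]
This is impossible if $K_0$ is large enough.
\end{proof}

\subsection{}
\label{section:conclusion}
It remains to add up the contributions of the different scales.

\begin{proof}[Proof of Proposition \ref{proposition}]
Put $T_i=\e^{-i}E^{0.64}$, and let $m$ be the smallest integer with $T_m\ge E/\e$.
Then $T_m<E/\e^2$.
Let $X_0$ be the set of points within distance $E2^{-T_m}$ of a root of a non-zero element of $\cF$.
Since $|\cF|\le2^E$ and $\a T_m\ge100E$, we have $\cH^\a(X_0)\le2^{-E}$ for large $E$.

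Let $X_1$ be the union of the sets $Z(K,T_i)$ over $1\le i\le m$ and all integers $K$ with
\[
K_0\le K\le2E^{0.36}\qquad\text{and}\qquad K^{8/7}T_i\ge E.
\]
For such $K$ we have $K^{7/4}\le4E^{0.63}\le T_i$ if $E$ is large, so Lemma \ref{lemma:clusters} applies.
It gives
\[
\cH^\a(Z(K,T_i))\le C2^{20\e T_i-\a T_i/2}\le C2^{-\a T_i/4}.
\]
There are at most $E$ sets in the union.
Hence $\cH^\a(X_0\cup X_1)\le2^{-E^{1/2}}$ for large $E$.

We show that $X(\cF,E)\subset X_0\cup X_1$ if $C_*$ is large enough.
Let $|x|\le R$ with $x\notin X_0\cup X_1$, and let $f\in\cF$ be non-zero with $\f_{f,x}(T_0)\le E$.
Write $\f=\f_{f,x}$ and $k_i=k_{f,x}(T_i)$.
By concavity,
\[
k_0T_0\le\f(T_0)-\f(0)\le2E.
\]
Thus $k_i\le2E^{0.36}$ and $\f(T_i)\le E+k_0T_m\le E^2$ for all $i\le m$.

Let $1\le i\le m$, and note that $\e T_i=T_{i-1}$.
Since $x\notin X_1$, at least one of the inequalities
\[
k_i<\e^2k_{i-1},\qquad k_i<K_0,\qquad k_i^{8/7}T_i<E
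\]
holds.
In each case we have
\[
k_iT_i\le\e k_{i-1}T_{i-1}+K_0T_i+E^{7/8}T_i^{1/8}.
\]
The numbers $T_i$ form a geometric progression that ends below $E/\e^2$.
Summing over $i$, we get $\sum_{i=0}^mk_iT_i\le CE$.
Therefore
\[
\f(T_m)\le\f(T_0)+\sum_{i=0}^{m-1}k_iT_{i+1}\le CE.
\]

Finally, $f$ has at most $E$ roots, and each of them has distance more than $E2^{-T_m}$ from $x$.
Hence $|f_j(x)|\le2^{jT_m}|f(x)|$ for all $j$, which means that $k_m=0$.
We conclude that
\[
|f(x)|=2^{-\f(T_m)}\ge2^{-CE},
\]
and the proposition follows.
\end{proof}

\end{document}
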